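\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue,linktocpage]{hyperref}

\newcommand{\bA}{{\mathbb A}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bL}{{\mathbb L}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\tC}{{\widetilde C}}
\newcommand{\T}{\Theta}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{definition}
\newtheorem{proposition}{Proposition}[section]
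\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{theoremi}{Theorem}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*)}

\begin{document}

\title[Motives of theta divisors in every characteristic]{Serre's conjecture on theta divisors in dimension at most five and every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Serre conjectured that the motives of two theta divisors on an abelian variety over a field agree modulo the Lefschetz motive. We prove this for abelian varieties of dimension at most five over every field, characteristic two included, with no hypothesis on the singularities of the divisors. For a smooth theta divisor in this range, it follows that the primal cohomology has coniveau at least one in every characteristic.
\end{abstract}

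\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $A$ be an abelian variety of dimension $g \ge 1$ over a field $k$, and let $\T \subset A$ be a theta divisor, that is, an ample effective divisor with $h^0(\cO_A(\T)) = 1$. With rational coefficients, the motive of $A$ has a canonical decomposition $h(A) = \bigoplus_i h^i(A)$ (see \cite{DM}). We set
\[
	h^{<g}(A) := h^0(A) \oplus \dots \oplus h^{g-1}(A).
\]

Serre conjectured that, if $\T'$ is a second theta divisor on $A$, then the difference of the motives of $\T$ and $\T'$ is divisible by the Lefschetz motive $\bL$ (see the introduction of \cite{BBE}). The two divisors need not define the same polarization, and they may be singular or reducible. For $k = \bF_q$ the conjecture implies that
\[
	\#\T(\bF_q) \equiv \#\T'(\bF_q) \pmod q.
\]
Berthelot, Bloch and Esnault proved this congruence for all $g$, using Witt vector cohomology \cite[Theorem~1.4]{BBE}. Their method does not produce algebraic cycles.

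For smooth $\T$, the conjecture is tied to the coniveau of the primal cohomology, the kernel of the Gysin map $H^{g-1}(\T) \to H^{g+1}(A)(1)$. Over $\bC$, this kernel was shown to be supported on a divisor in \cite{IvS} for $g = 4$ and in \cite{ITW} for $g = 5$. The corresponding summand of $h(\T)$ was constructed in \cite{Diaz}.

We prove the conjecture for $g \le 5$, in a form which identifies the motive of $\T$ modulo $\bL$.

\begin{theoremi}\label{main}
Let $\T$ be a theta divisor on an abelian variety $A$ of dimension $g \le 5$ over an arbitrary field.
\begin{enumerate}
\item The cone of the restriction map $h^{<g}(A) \to h(\T)$ is the tensor product of $\bL$ with an effective motive.
\item For every theta divisor $\T'$ on $A$, the class $[h(\T)] - [h(\T')]$ is divisible by $[\bL]$ in the Grothendieck ring of effective Chow motives.
\item If $\T$ is smooth, then $h(\T) \cong h^{<g}(A) \oplus (K \otimes \bL)$ for an effective Chow motive $K$. Consequently $\CH_0(\T)_\bQ \to \CH_0(A)_\bQ$ is injective, and the $\ell$-adic primal cohomology of $\T$ is supported on a divisor.
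\end{enumerate}
\end{theoremi}

We do not prove the conjecture for $g \ge 6$. Remark~\ref{higher} records what the method gives there.

The starting point is the generic case in characteristic zero, where $A$ is a Prym variety. There we compute the motive of the special subvarieties (\cite{Wel81}, \cite{Bea82}) attached to the canonical system in two ways, once by mapping them to the Prym variety and once by mapping them to the canonical system.

The main problem is to pass from this one case to all theta divisors in all characteristics. Congruences modulo $\bL$ do not specialize in general, as one sees by degenerating a constant elliptic curve to a cuspidal cubic. The theorems of Koll\'ar \cite{Kol} and Ein--Lazarsfeld \cite{EL} on the singularities of $\T$ rest on vanishing theorems in characteristic zero, and the theory of degenerate Prym varieties in \cite{Bea77} excludes characteristic two.

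We therefore work with the total space of the universal theta divisor over $\bZ[1/n]$. If it were regular, a motivic version of Esnault's purity argument \cite{Esn} would suffice. It is not regular, but we show that the argument also applies to the total space of a generically smooth family of nodal curves over a regular base. The algebraic heat equation of Welters \cite{Wel83} gives the universal theta divisor this local structure, except at very degenerate points of the fibers. We rule out such points on irreducible theta divisors with $g \le 5$ by multiplicity estimates, which use differentiation along subvarieties as in \cite{Nak}.

Section~\ref{secMotives} sets up congruences of motives and introduces the singularities to which the purity argument applies. Section~\ref{secPrym} treats the generic case. In Section~\ref{secUniversal} we describe the universal theta divisor locally, and in Section~\ref{secMult} we exclude the degenerate points. These results are combined in Section~\ref{secProof}. The Appendix, Section~\ref{secApp}, contains the proofs of the formal properties of effective motives used throughout.

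\section*{Notation}

Schemes are separated and of finite type over $\bZ$ or over a field. We write $\DM(X)$ for the category of constructible Beilinson motives on $X$, with unit $\one_X$, and $\bL := \one(-1)[-2]$. We use the six operations, localization, continuity, absolute purity and invariance under finite universal homeomorphisms \cite[\S\S14--15]{CD}. Over a field, $\DM$ is Voevodsky's category of geometric motives with rational coefficients over the perfect closure \cite[\S16]{CD}, and Chow motives are taken over the perfect closure. For $a : X \to \Spec k$ we put $h(X, M) := a_* M$, $h(X) := a_* \one_X$ and $h_c(X) := a_! \one_X$.

Differential operators are understood in the sense of Grothendieck, so they include divided powers of derivations. A \emph{derivative of order $\le r$} of a function is its image under an operator of order $\le r$.

If $Z$ is a subvariety of $A$, then $\deg Z := \T^{\dim Z} \cdot Z$, and $m(Z)$ is the multiplicity of $\T$ at a general point of $Z$. Sums of subvarieties are taken for the group law, and $jZ$ is the sum of $j$ copies of $Z$.

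\section{Congruences of motives}\label{secMotives}

\subsection{Effective motives}
Let $\cC(X) \subset \DM(X)$ be the thick subcategory generated by the motives $f_* \one_V$ with $f : V \to X$ proper. We call its objects \emph{effective}; they are the cohomological motives of \cite{AZ} and \cite{PL}. Put $\cN(X) := \cC(X) \otimes \bL \subset \cC(X)$. A morphism of effective motives is a \emph{congruence} if its cone lies in $\cN(X)$. We write $M \equiv M'$ if $M$ and $M'$ are isomorphic in $\cC(X)/\cN(X)$.

\begin{lemma}\label{formal}
The categories $\cN$ have the following properties.
\begin{enumerate}
\item They are stable under pullback, proper pushforward and tensor product with effective motives.
\item A motive $M \in \DM(X)$ lies in $\cN(X)$ if, for every point $x \in X$, its pullback to some finite extension of $k(x)$ lies in $\cN$. If this holds at the generic points of $X$, then $M$ lies in $\cN$ over a dense open subset.
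\item They are stable under $i^!$ and $j_*$, for closed immersions $i$ and open immersions $j$.
\item If $X$ is regular and $i : Z \to X$ is closed and nowhere dense, then $i^! \one_X \in \cN(Z)$.
\end{enumerate}
\end{lemma}

The proof is in the Appendix. Part (b) and proper base change give the next statement.

\begin{lemma}\label{fibers}
Let $f : V \to X$ be proper. If each reduced geometric fiber of $f$ is a nonempty projective space or a union of two lines meeting in a point, then $\one_X \to f_* \one_V$ is a congruence. \qed
\end{lemma}

\subsection{Chow motives}\label{chow}
Over a field $k$, the effective Chow motives form the heart of a bounded weight structure on $\cC(k)$. We need two consequences (see \cite[Theorem~5.3.1, \S6 and Proposition~8.1.1]{Bon}, and also \cite{KS}). First, the Grothendieck ring of $\cC(k)$ is that of effective Chow motives. Second, the morphisms between two effective Chow motives in $\cC(k)/\cN(k)$ are the morphisms of Chow motives, modulo those which factor through $M \otimes \bL$ for an effective Chow motive $M$.

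\subsection{Abelian varieties}\label{abelian}
For an abelian scheme $a : \cA \to S$ there is a decomposition $a_* \one = \bigoplus_i h^i(\cA)$, compatible with base change, such that $[n]^*$ acts on $h^i(\cA)$ as $n^i$ and $h^i(\cA) \cong \Sym^i h^1(\cA)$ (see \cite{DM} and \cite{AHP}). Over a field, a symmetric ample class $\xi$ induces isomorphisms
\begin{equation}\label{lefschetz}
	\xi^{g-i} : h^i(A) \otimes \bL^{g-i} \xrightarrow{\ \sim\ } h^{2g-i}(A) \qquad (0 \le i \le g)
\end{equation}
by \cite{Kun}. In particular $h^i(A) \in \cN(k)$ for $i > g$.

\begin{definition}
A theta divisor $\T \subset A$ has \emph{property} (S) if $h^{<g}(A) \to h(\T)$ is a congruence.
\end{definition}

By Lemma~\ref{formal}, property (S) is preserved by field extensions and can be checked after a finite one.

\begin{lemma}\label{split}
If $\T$ is smooth, then $h^{<g}(A) \to h(\T)$ has a left inverse which factors through the Gysin map.
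\end{lemma}
\begin{proof}
Write the class of $\T$ in $\Pic(A)_\bQ$ as $\xi + \xi'$, with $\xi$ symmetric and $\xi'$ antisymmetric. Restriction followed by the Gysin map is multiplication by $\xi + \xi'$. Here $\xi$ sends $h^i$ to $h^{i+2} \otimes \bL^{-1}$ and $\xi'$ sends $h^i$ to $h^{i+1} \otimes \bL^{-1}$. For $i < g$, the first map has a left inverse $\Lambda_i$ by \eqref{lefschetz}. Let $\Lambda$ be the sum of the $\Lambda_i$, extended by zero to the other summands of $h(A) \otimes \bL^{-1}$. On $h^{<g}(A)$, the map $\Lambda \circ (\xi + \xi')$ is the identity plus a map which lowers $i$, so it is invertible.
\end{proof}

\begin{lemma}\label{products}
If $\T$ is not geometrically integral then, after a finite extension of $k$,
\[
	A = A_1 \times A_2, \qquad \T = (\T_1 \times A_2) + (A_1 \times \T_2)
\]
for theta divisors $\T_i$ on nonzero abelian varieties $A_i$. If both $\T_i$ have property (S), then so does $\T$.
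\end{lemma}
\begin{proof}
The first assertion is classical; we recall an argument valid in every characteristic. Over $\bar k$, write $\T = D + D'$ with $D$, $D'$ effective and nonzero. Put $e := \varphi_\T^{-1} \varphi_D$, where $\varphi_D(y) = t_y^* D - D \in \Pic^0(A)$. For $y \in A$, the divisor $t_{(1-e)y}^* D + t_{-ey}^* D'$ is linearly equivalent to $\T$, hence equal to it. As $A$ is connected, $D$ is stable under $A_2 := (1-e)A$ and $D'$ is stable under $A_1 := eA$. In particular $e(1-e) = 0$, which gives the decomposition.

Let $U := A \setminus \T$. By the triangle $h_c(U) \to h(A) \to h(\T)$, and since $h^i(A) \in \cN(k)$ for $i > g$, property (S) says that $h_c(U) \to h^g(A)$ is a congruence. With the evident notation, $U = U_1 \times U_2$, and all K\"unneth summands of $h^g(A)$ other than $h^{g_1}(A_1) \otimes h^{g_2}(A_2)$ lie in $\cN(k)$. A tensor product of congruences is a congruence, so the second assertion follows.
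\end{proof}

By induction on $g$, the lemma also shows that theta divisors are geometrically reduced.

\subsection{Mild schemes}
We single out the property of regular schemes in Lemma~\ref{formal}(d).

\begin{definition}
A scheme $X$ is \emph{mild} if $i^! \one_X \in \cN(Z)$ for every nowhere dense closed subscheme $i : Z \to X$.
\end{definition}

This condition is local in the \'etale topology. Indeed, $i^!$ commutes with \'etale pullback, so mildness descends along \'etale covers by Lemma~\ref{formal}(b). It ascends by Lemma~\ref{formal}(c), because a nowhere dense closed subset of an \'etale $X$-scheme lies in the preimage of such a subset of $X$.

\begin{lemma}\label{nodal}
Let $T$ be regular and connected, and let $b$ be a nonzero function on $T$. Then the conic bundle $X := \{uv = bw^2\} \subset \bP^2 \times T$ is mild.
\end{lemma}
\begin{proof}
Let $q : X \to T$ be the projection, $V \subset T$ the zero locus of $b$, and $W := q^{-1}(V)$. The locus $D := \{u = v = 0\} \subset W$ maps isomorphically to $V$, and $X \setminus D$ is smooth over $T$, hence regular. Denote the inclusions of $V$ in $T$, and of $W$ and $D$ in $X$, by $i_V$, $i_W$ and $i_D$.

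By Lemma~\ref{fibers} and Lemma~\ref{formal}(c),(d), the motive
\[
	q_* i_W^! \one_X \cong i_V^! q_* \one_X
\]
lies in $\cN(V)$. Let $j$ be the inclusion of $W \setminus D$ in $W$. Then $j^* i_W^! \one_X$ lies in $\cN$, since $X \setminus D$ is regular. So the last two terms of the localization triangle
\[
	q_* i_D^! \one_X \to q_* i_W^! \one_X \to q_* j_* j^* i_W^! \one_X
\]
lie in $\cN(V)$. As $D \cong V$, we get $i_D^! \one_X \in \cN(D)$.

Now let $i : Z \to X$ be closed and nowhere dense. The exceptional pullback of $i^! \one_X$ to $Z \cap D$ lies in $\cN$ by what we just proved and Lemma~\ref{formal}(c). Its restriction to $Z \setminus D$ lies in $\cN$ by regularity. Localization gives $i^! \one_X \in \cN(Z)$.
\end{proof}

\section{The generic case}\label{secPrym}

In this section $k$ has characteristic zero, and we replace it by finite extensions as needed. Let $\tC \to C$ be a connected \'etale double cover of a smooth projective curve of genus $g + 1$, and let $A$ be its Prym variety.

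\subsection{Special subvarieties}
Let $\Sigma \subset \tC^{(2g)}$ be the preimage of the canonical system $|K_C| \cong \bP^g$ under the map of symmetric powers $\tC^{(2g)} \to C^{(2g)}$. The line bundles on $\tC$ with norm $K_C$ form two translates $P^+$ and $P^-$ of $A$, on which $h^0$ is even and odd respectively. The effective locus $\Xi \subset P^+$ is a theta divisor for the Prym polarization \cite{Mum}. Thus $\Sigma$ maps onto $\Xi \amalg P^-$, and the fibers are complete linear systems. Lemma~\ref{fibers} gives
\begin{equation}\label{first}
	h(\Sigma) \equiv h(\Xi) \oplus h(P^-) \equiv h(\Xi) \oplus h^{<g}(A) \oplus h^g(A).
\end{equation}

\subsection{Changing signs}
The second computation of $h(\Sigma)$ uses the rank one local systems on symmetric powers that occur in geometric class field theory, and their triviality on $|K_C|$ (compare \cite{Sch}).

The group $W_d := \{\pm 1\}^d \rtimes S_d$ acts on $\tC^d$, with quotient map $q : \tC^d \to C^{(d)}$. For a rational representation $R$ of $W_d$, put $F(R) := (q_* \one \otimes R)^{W_d}$. For a subgroup $G$, the motive $F(\bQ[W_d/G])$ is the pushforward of the unit from $\tC^d/G$, as one checks at geometric points.

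Let $\chi_d$ be the character of $W_d$ which multiplies the $d$ signs and is trivial on $S_d$. The covering involution of $\tC$ has no fixed points, so the stabilizer of each point of $\tC^d$ lies in $\ker \chi_d$. Hence $\tC^d/\ker \chi_d \to C^{(d)}$ is an \'etale double cover for $d \ge 1$. Let $\eta_d := F(\chi_d)$ be the associated rank one motive, and $\eta_0 := \one$. If $s_{a,b} : C^{(a)} \times C^{(b)} \to C^{(a+b)}$ is the sum map, then
\begin{equation}\label{multiplicative}
	s_{a,b}^* \eta_{a+b} \cong \eta_a \boxtimes \eta_b.
\end{equation}
The anti-invariant part of $h(\tC)$ is $h^1(A)$, so
\begin{equation}\label{symmetric}
	h(C^{(a)}, \eta_a) \cong \Sym^a h^1(A) \cong h^a(A).
\end{equation}

\begin{lemma}\label{second}
We have $h(\Sigma) \equiv h^{<g}(A)^{\oplus 2} \oplus h^g(A)$.
\end{lemma}
\begin{proof}
Let $d = 2g$. The representation $\bQ[W_d/S_d]$ is the space of functions on $\{\pm 1\}^d$. Sorting the characters of this group by their number $b$ of nontrivial factors gives
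\[
	\bQ[W_d/S_d] \cong \bigoplus_{a+b=d} \operatorname{Ind}_{W_a \times W_b}^{W_d} (1 \boxtimes \chi_b).
\]
So the pushforward of the unit from $\tC^{(d)}$ to $C^{(d)}$ is $\bigoplus (s_{a,b})_* (\one \boxtimes \eta_b)$. Put $X_{a,b} := s_{a,b}^{-1}(|K_C|)$, with projections $p_1$ and $p_2$. By proper base change,
\[
	h(\Sigma) \cong \bigoplus_{a+b=2g} h(X_{a,b}, p_2^* \eta_b).
\]
Since $|K_C|$ is geometrically simply connected, we may assume that $\eta_d$ is trivial on it. Then $p_1^* \eta_a \cong p_2^* \eta_b$ on $X_{a,b}$, by \eqref{multiplicative}.

The fiber of $p_1$ over a divisor $D$ is $|K_C - D|$, which is nonempty if $a \le g$. In that case Lemma~\ref{fibers}, the projection formula and \eqref{symmetric} give $h(X_{a,b}, p_2^* \eta_b) \equiv h^a(A)$. If $a > g$ then $b < g$, and the same argument with $p_2$ gives $h^b(A)$.
\end{proof}

\begin{proposition}\label{generic}
If $\Xi$ is smooth, then every translate $\T \subset A$ of $\Xi$ has property (S).
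\end{proposition}
\begin{proof}
By Lemma~\ref{split}, $h(\T) = h^{<g}(A) \oplus R$ for a Chow motive $R$. Put $M := h^{<g}(A)^{\oplus 2} \oplus h^g(A)$. Comparing \eqref{first} with Lemma~\ref{second}, we find
\[
	R \oplus M \equiv M.
\]
Let $E$ be the endomorphism ring of $M$ in $\cC(k)/\cN(k)$. Transporting the inclusion of $M$ in $R \oplus M$ and the projection onto it gives $u, v \in E$ with $vu = 1$, such that the idempotent $1 - uv$ has image $R$.

The motive $M$ is finite-dimensional, so its homologically trivial endomorphisms are nilpotent \cite[Proposition~7.5 and Example~9.1]{Kim}. By Paragraph~\ref{chow}, $E$ is a quotient of the endomorphism ring of the Chow motive $M$. Therefore $E$ has a nil ideal $I$ with $\dim_\bQ E/I < \infty$. A left inverse in $E/I$ is also a right inverse, so $1 - uv \in I$. A nilpotent idempotent vanishes, and hence $R \in \cN(k)$.
\end{proof}

\section{The universal theta divisor}\label{secUniversal}

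\subsection{The family}\label{family}
Fix $g \ge 1$ and $n \ge 3$. Principally polarized abelian schemes of relative dimension $g$ with a level $n$ structure have a fine moduli scheme, which is smooth over $\bZ[1/n]$ (see \cite[Chapter~7]{GIT} and \cite[Chapter~I]{FC}). The theta divisors inducing the universal polarization form a torsor $S$ under the universal abelian scheme. So $S$ is smooth over $\bZ[1/n]$, and it represents abelian schemes with a level structure and a relative theta divisor. Let
\[
	a : \cA \to S, \qquad \cT \subset \cA, \qquad f : \cT \to S
\]
be the universal objects. We write $\theta$ for a local equation of $\cT$.

The generic points of $S$ have characteristic zero, and the fibers of $f$ over them are smooth \cite{AM}. All fibers of $f$ are geometrically reduced. Hence $\cT$ is regular in codimension one.

\begin{proposition}\label{specialize}
Let $S' \subset S$ be an open subset with $f^{-1}(S')$ mild. If the fibers of $f$ over the generic points of $S'$ have property (S), then so do all fibers over $S'$.
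\end{proposition}
\begin{proof}
We restrict everything to $S'$. Let $N$ be the cone of $h^{<g}(\cA) \to f_* \one_\cT$; it commutes with base change. By Lemma~\ref{formal}(b), there is a dense open subset $j : U \to S'$ with $j^* N \in \cN(U)$. Let $i : Z \to S'$ be its complement.

By flatness, the preimages of $Z$ in $\cA$ and in $\cT$ are nowhere dense. Both schemes are mild, and exceptional pullback commutes with pushforward. So $i^! a_* \one$ and $i^! f_* \one$ lie in $\cN(Z)$. Since $h^{<g}(\cA)$ is a summand of $a_* \one$, we obtain $i^! N \in \cN(Z)$. The triangle
\[
	i_* i^! N \to N \to j_* j^* N
\]
and Lemma~\ref{formal}(c) now give $N \in \cN(S')$.
\end{proof}

\subsection{The heat equation}
Call an $\cO_S$-linear differential operator of order $\le 2$ on an open subset of $\cA$ \emph{admissible} if its second order symbol is translation invariant, that is, pulled back from an open subset of $S$. Operators of order $\le 1$ are admissible. Locally, every $\cO_S$-linear operator of order $\le 2$ is an $\cO_\cA$-linear combination of admissible ones. The next lemma is the construction of \cite[\S1]{Wel83}, carried out over $S$.

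\begin{lemma}\label{heat}
Let $P$ be admissible. Locally on $\cA$ there is a derivation $\delta_P$ of $\cO_\cA$, lifting a derivation of $\cO_S$, such that
\[
	\delta_P \theta \equiv P\theta \pmod \theta.
\]
\end{lemma}
\begin{proof}
We may replace $S$ by an affine open subset. Let $L := \cO_\cA(\cT)$, and regard $\theta$ as its canonical section. Choose an affine cover $(U_\alpha)$ of $\cA$ and $\cO_S$-linear operators $P_\alpha$ of order $\le 2$ on $L|_{U_\alpha}$, all with the same symbol as $P$, one of them being $P$ itself. Then $P_\alpha - P_\beta$ has order $\le 1$; let $v_{\alpha\beta}$ be its symbol.

Let $\epsilon^2 = 0$. Glue the schemes $U_\alpha[\epsilon]$ by $1 + \epsilon v_{\alpha\beta}$, and the pullbacks of $L$ by $1 + \epsilon(P_\alpha - P_\beta)$. The sections $\theta + \epsilon P_\alpha \theta$ are compatible with this gluing. We obtain a deformation $(\cA', \cT')$ of $(\cA, \cT)$ over $S[\epsilon]$. The zero section lifts, so $\cA'$ is an abelian scheme \cite[Theorem~6.14]{GIT}. The level structure lifts too, and $\cT'$ is a relative theta divisor.

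By the universal property of $S$, there is a morphism $\cA' \to \cA$, lying over a morphism $S[\epsilon] \to S$, which is the identity modulo $\epsilon$ and pulls $\cT$ back to $\cT'$. On $U_\alpha[\epsilon]$ it is given by $1 + \epsilon \delta$, for a derivation $\delta$ lifting one of $\cO_S$. Then $\theta + \epsilon \delta \theta$ and $\theta + \epsilon P_\alpha \theta$ generate the same ideal, as required.
\end{proof}

If $P = t$ is a vertical vector field, we take $\delta_t = t$.

\subsection{Degenerate points}
We now name the points at which the heat equation does not help.

\begin{definition}\label{degenerate}
Let $\T$ be a theta divisor over an algebraically closed field of characteristic $p > 0$, with local equation $\theta$ at a point $x \in \T$. We call $x$ \emph{degenerate} in the following cases:
\begin{itemize}
\item $p \ge 5$ and $\theta \in \fm_x^4$;
\item $p \le 3$ and all derivatives of $\theta$ of order $\le 2$ lie in $\fm_x^3$.
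\end{itemize}
\end{definition}

\begin{proposition}\label{local}
Let $x$ be a closed point of $\cT$ which is not degenerate in its geometric fiber over $S$. Then $\cT$ is mild in a neighborhood of $x$.
\end{proposition}
\begin{proof}
The residue field $\kappa$ of $x$ is finite; let $p$ be its characteristic. If $(\delta\theta)(x) \ne 0$ for some derivation $\delta$ of $\cO_\cA$, then $\cT$ is smooth over $\bZ$ at $x$ and we are done. Assume otherwise. By Lemma~\ref{heat}, $(Q\theta)(x) = 0$ for every $\cO_S$-linear operator $Q$ of order $\le 2$. In other words, the fiber has multiplicity at least $3$ at $x$.

The Hessian $H(\delta, \delta') := (\delta \delta' \theta)(x)$ is a symmetric bilinear form on $T_{\cA/\bZ} \otimes \kappa$. For admissible $P$ and $P'$ we claim that
\begin{equation}\label{hessian}
	H(\delta_{P'}, \delta_P) = (P P' \theta)(x).
\end{equation}
Indeed, $\delta_{P'}$ applied to a multiple of $\theta$ vanishes at $x$, so the left side is $(\delta_{P'} P \theta)(x)$. The commutator $[\delta_{P'}, P]$ is $\cO_S$-linear of order $\le 2$, so this equals $(P \delta_{P'} \theta)(x)$. Finally, $P$ applied to a multiple of $\theta$ vanishes at $x$, which gives \eqref{hessian}.

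Suppose that $H$ has rank at most $1$. If $p = 2$, then $H$ is alternating, because the square of a derivation is a derivation modulo $2$. So $H = 0$. By \eqref{hessian}, the restriction of each $P'\theta$ to the fiber lies in $\fm_x^3$, and $x$ is degenerate.

If $p$ is odd, write $H = \lambda \otimes \lambda$ over $\bar\kappa$. For an invariant vertical vector field $t$ we have $\lambda(t)^2 = (t^2\theta)(x) = 0$. Hence $(t P' \theta)(x) = 0$ for all admissible $P'$. For $p \ge 5$, this means that the fiber has multiplicity at least $4$ at $x$. For $p = 3$, the operator $t^3$ is a derivation modulo $3$, so $t^4$ has order $\le 2$ on the fiber, and
\[
	\lambda(\delta_{t^2})^2 = (t^4 \theta)(x) = 0.
\]
Thus \eqref{hessian} vanishes whenever $P$ and $P'$ are of the form $t$ or $t^2$. Together with $1$, such operators generate all operators of order $\le 2$ on the fiber. So $x$ is degenerate in each case, contrary to our assumption.

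Therefore $H$ has rank at least $2$, and it is nondegenerate on some plane $\Pi \subset T_{\cA/\bZ} \otimes \kappa$. Let $r$ be the codimension of $\Pi$. As $\kappa$ is finite, we can choose $r$ functions vanishing at $x$ whose differentials cut out $\Pi$. Near $x$, they define a smooth morphism $\cA \to \bA^r_\bZ$ of relative dimension $2$. On its fiber through $x$, the function $\theta$ has a zero with vanishing differential and nondegenerate Hessian. So $\cT \to \bA^r_\bZ$ is, near $x$, a flat family of curves with a node at $x$.

It follows that $\cT$ is \'etale locally isomorphic at $x$ to $\{uv = b\} \subset \bA^2 \times T$, where $T$ is connected and \'etale over $\bA^r_\bZ$, and $b$ is a function on $T$ \cite[Tag~0CBY]{Stacks}. We have $b \ne 0$ because $\cT$ is regular in codimension one. Now apply Lemma~\ref{nodal}.
\end{proof}

\section{Points of high multiplicity}\label{secMult}

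In this section $k$ is algebraically closed of characteristic $p > 0$, $2 \le g \le 5$, and $\T$ is irreducible. We will show that $\T$ has no degenerate point. After a translation, it is enough to consider the origin.

\subsection{Differentiation}
For irreducible subvarieties $Y \subseteq Z$ of $A$, put
\[
	\rho_Y(Z) := \frac{\mult_Y Z}{\deg Z}.
\]
Thus $\rho_Y(A) = 1/g!$ and $\rho_Y(Y) = 1/\deg Y$. We write $\rho$ for $\rho_{\{0\}}$.

\begin{lemma}\label{cut}
Let $Y \subsetneq Z$ be irreducible. Suppose that all derivatives of $\theta$ of order $\le m(Z)$ vanish to order at least $e \ge 1$ along $Y$; this is automatic for $e \le m(Y) - m(Z)$. Then $Z$ contains an irreducible $Z' \supseteq Y$ of codimension one with
\[
	\rho_Y(Z') \ge e \, \rho_Y(Z).
\]
In particular, if $Z$ is a curve, then $\rho_Y(Z) \le 1/e$.
\end{lemma}
\begin{proof}
Let $r := m(Z)$. The derivatives of $\theta$ of order less than $r$ vanish on $Z$. So the terms of degree $r$ in the Taylor expansions of $\theta$ define a nonzero section of $\Sym^r \Omega_A \otimes \cO_Z(\T)$. Since $\Omega_A$ is trivial, some component of it is a nonzero section of $\cO_Z(\T)$, given locally by a derivative of $\theta$ of order $\le r$. The cycle of zeros of this section has degree $\deg Z$ and multiplicity at least $e \cdot \mult_Y Z$ along $Y$. One of its components has the required property.
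\end{proof}

\subsection{Abelian subvarieties}\label{complement}
Let $B \subset A$ be an abelian subvariety and $D := \chi(\cO_B(\T))$. The kernel $B'$ of $A \cong \Pic^0(A) \to \Pic^0(B)$ is the complementary abelian subvariety. The scheme $B \cap B'$ is the kernel of the induced polarization on $B$, and also of the one on $B'$. Hence
\[
	\chi(\cO_{B'}(\T)) = D, \qquad B \cdot B' = D^2.
\]
If $D = 1$, then $A = B \times B'$ as a polarized variety. As $\T$ is irreducible, we have $D \ge 2$ unless $B = 0$ or $B = A$.

\subsection{Curves through the origin}
Let $\Gamma \subset A$ be an irreducible curve through $0$, of degree $d$ and multiplicity $\mu$ at $0$. Let $B$ be the abelian subvariety it generates. For an irreducible $Z$, either $\dim(Z + \Gamma) = \dim Z + 1$, or $Z$ is stable under $B$. In particular $(\dim B)\Gamma = B$.

\begin{lemma}\label{curves}
With this notation, the following hold.
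\begin{enumerate}
\item We have $\mu \le d$. If $B = A$, then $d - \mu \ge g - 1$.
\item If $2\mu > d$, then $m(Z + \Gamma) \ge m(Z) - 1$ for every irreducible $Z \subseteq A$.
\item If $2\mu > d$, then $\dim B \ge 2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $y \in \T$, the translate $\T - y$ passes through $0$. For general such $y$ it does not contain $\Gamma$, because $\T$ has finite stabilizer. Its pullback to the normalization $\widetilde\Gamma$ is then the sum of a fixed divisor of degree $\mu$ and an effective divisor $R_y$ of degree $d - \mu$. If $B = A$, the map $\Pic^0(A) \to \Pic^0(\widetilde\Gamma)$ is finite, so the classes of the $R_y$ form a family of dimension $g - 1$. This proves (a).

Let $z \in A$. If $m(z + \Gamma) \le m(z) - 2$, then Lemma~\ref{cut} applied to $z \in z + \Gamma$ gives $\mu/d \le 1/2$. This proves (b).

If $\dim B = 1$ then $\Gamma = B$ and $\mu = 1$, while $d \ge 2$ by Paragraph~\ref{complement}. This proves (c).
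\end{proof}

\subsection{Odd characteristic}
Here we use the following consequence of Beauville's classification \cite[Theorems~4.10, 5.4 and 6.4]{Bea77}: in characteristic different from $2$, a principally polarized abelian variety of dimension $g = 4$ or $5$ with $\dim \Sing \T \ge g - 3$ is a product or a hyperelliptic Jacobian.

\begin{proposition}\label{odd}
If $p$ is odd, then $\T$ has no degenerate point.
\end{proposition}
\begin{proof}
Suppose that $0$ is degenerate. In both cases of Definition~\ref{degenerate}, the derivatives of $\theta$ of order $\le 1$ lie in $\fm_0^3$, and those of order $\le 2$ lie in $\fm_0^2$.

Two applications of Lemma~\ref{cut}, starting from $A$, give a subvariety of codimension $2$ with $\rho \ge 9/g!$. If $g \le 3$, it is a point or a curve with $\rho > 1$, which contradicts Lemma~\ref{curves}(a) in the second case and is absurd in the first. So $g \ge 4$.

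Assume that $A$ is a hyperelliptic Jacobian. The multiplicity of $\T$ at a line bundle of degree $g - 1$ is the dimension of its space of sections \cite{Kem}. By Clifford's theorem it is at most $3$, with equality at no more than one point. Hence $p = 3$, and every $Z$ of positive dimension has $m(Z) \le 2$. We can therefore apply Lemma~\ref{cut} with $e = 3$ a total of $g$ times. This gives $3^g \le g!$, which is false.

So $\dim \Sing \T \le 1$, and every $Z$ of dimension at least $2$ has $m(Z) \le 1$. Applying Lemma~\ref{cut} with $e = 3$ a total of $g - 1$ times, we obtain a curve $\Gamma$ with
\[
	\rho(\Gamma) \ge \frac{3^{g-1}}{g!} > \frac12.
\]
The derivatives of order $\le 2$ lie in $\fm_0^2$, so the last statement of Lemma~\ref{cut} forces $m(\Gamma) \ge 3$. By Lemma~\ref{curves}(b),(c), the sum $\Gamma + \Gamma$ is a surface contained in $\Sing \T$. This is a contradiction.
\end{proof}

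\subsection{Characteristic two}
In this case we assume nothing about the dimension of $\Sing \T$.

\begin{proposition}\label{two}
If $p = 2$, then $\T$ has no degenerate point.
\end{proposition}
\begin{proof}
Suppose that $0$ is degenerate. Let $z_1, \dots, z_g$ be local coordinates at $0$, with divided partial derivatives $\partial^{[I]}$. Recall that
\[
	\partial^{[I]} \partial^{[J]} = \binom{I+J}{I} \partial^{[I+J]}.
\]
Every multi-index of size at most $4$, other than the exponents of the $z_i^4$, can be written as $I + J$ with $|I|, |J| \le 2$ and $\binom{I+J}{I}$ odd. Indeed, we split an entry equal to $3$ as $2 + 1$ and leave the other entries whole. Since $\partial^{[I]} \partial^{[J]} \theta$ vanishes at $0$, it follows that
\[
	\theta \in (z_1^4, \dots, z_g^4) + \fm_0^5.
\]
Operators of order $\le 3$ commute with multiplication by $z_i^4$. So the derivatives of $\theta$ of order $\le 1$ lie in $\fm_0^4$, and those of order $\le 3$ lie in $\fm_0^2$.

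We first find a curve $\Gamma$ through $0$ with $2\mu > d$. Two applications of Lemma~\ref{cut} give a subvariety $Z$ of dimension $g - 2$ with $\rho(Z) \ge 16/g!$; in particular $g \ge 3$. If there were no such curve, then $\T - 2E$ would be nef on the blowup of $A$ at $0$, where $E$ is the exceptional divisor. Its top power on the proper transform of $Z$ would then be nonnegative, that is, $\rho(Z) \le 2^{2-g}$. But $16 \cdot 2^{g-2} > g!$ for $g \le 5$. So $\Gamma$ exists.

The last statement of Lemma~\ref{cut} gives $m(\Gamma) \ge 4$. By Lemma~\ref{curves}(b),
\begin{equation}\label{sums}
	m(j\Gamma) \ge 5 - j \qquad (j \ge 1).
\end{equation}
Let $B$ be generated by $\Gamma$, and let $D$ and $B'$ be as in Paragraph~\ref{complement}. We have $\dim B \ge 2$ by Lemma~\ref{curves}(c), and we exclude the remaining dimensions in turn.

Suppose $\dim B = 2$. Then $B \subset \T$ by \eqref{sums}, so $B \ne A$ and $D \ge 2$. The geometric genus of $\Gamma$ is at least $2$, so adjunction on $B$ gives $\Gamma^2 \ge \mu(\mu - 1) + 2$. By the Hodge index theorem,
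\[
	(2\mu - 1)^2 \ge d^2 \ge 2D \cdot \Gamma^2 \ge 4\mu^2 - 4\mu + 8,
\]
which is impossible.

Suppose $\dim B = 3$. Then $m(B) \ge 2$ by \eqref{sums}, so $g = 5$ because $\T$ is reduced. For general $y \in B$, the divisors $\T$ and $\T + y$ are distinct, irreducible and singular along $B$. Their intersection cycle therefore contains $B$ with coefficient at least $4$. Effective cycles of complementary dimension on $A$ have nonnegative intersection, so
\[
	2D = \T^2 \cdot B' \ge 4 \, B \cdot B' = 4D^2,
\]
which is impossible.

If $\dim B = 4$, then $B \subseteq \T$ by \eqref{sums}. Hence $\T = B$, which is not ample.

Finally, suppose $\dim B = 5$, so that $B = A$. If $Z$ is irreducible of codimension $c$, then $Z + c\Gamma = A$. Lemma~\ref{curves}(b) then gives $m(Z) \le c$. Now apply Lemma~\ref{cut} with $Y = \Gamma$ four times, starting from $A$. Since $m(\Gamma) \ge 4$, we may take $e = 4, 3, 2, 1$ successively. The last subvariety obtained is $\Gamma$ itself, so
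\[
	\frac1d = \rho_\Gamma(\Gamma) \ge \frac{4!}{5!},
\]
and $d \le 5$. On the other hand, $d - \mu \ge 4$ by Lemma~\ref{curves}(a). Together with $2\mu > d$, this gives $d \ge 9$, a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{secProof}

\begin{proposition}\label{integral}
If $g \le 5$, then every geometrically integral theta divisor has property (S).
\end{proposition}
\begin{proof}
Choose $n \ge 3$ invertible in the ground field, and consider the family of Paragraph~\ref{family}. The locus $S^\circ \subset S$ over which the fibers of $f$ are geometrically integral is open, since $f$ is proper and flat. After a finite extension, the given divisor is a base change of a fiber over $S^\circ$.

No closed point of $f^{-1}(S^\circ)$ is degenerate in its fiber. This is clear for $g = 1$, and otherwise follows from Propositions~\ref{odd} and~\ref{two}. By Proposition~\ref{local}, $f^{-1}(S^\circ)$ is mild.

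Since $g \le 5$, the generic principally polarized abelian variety of dimension $g$ in characteristic zero becomes, over a finite extension, the Prym variety of an \'etale double cover of a smooth curve (Wirtinger; see \cite[\S6]{Bea77}). Its theta divisor is smooth. By Proposition~\ref{generic}, the fibers over the generic points of $S^\circ$ have property (S). Proposition~\ref{specialize} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Part (a) says that $\T$ has property (S). This follows from Proposition~\ref{integral} and Lemma~\ref{products}, by induction on $g$.

By (a), both $[h(\T)]$ and $[h(\T')]$ differ from $[h^{<g}(A)]$ by a multiple of $[\bL]$ in the Grothendieck ring of $\cC(k)$. This gives (b), by Paragraph~\ref{chow}.

For (c), write $h(\T) = h^{<g}(A) \oplus R$, where $R$ is the kernel of the left inverse in Lemma~\ref{split}. By (a), $R$ vanishes in $\cC(k)/\cN(k)$. By Paragraph~\ref{chow}, its identity map factors through $M \otimes \bL$ for an effective Chow motive $M$. So $R \cong K \otimes \bL$ with $K$ a summand of $M$.

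In particular, the projector $\pi$ onto $R$ acts as zero on $0$-cycles, over every extension of $k$. Hence $\CH_0(\T)_\bQ = \operatorname{Hom}(h(\T), \one)$ maps isomorphically to $\operatorname{Hom}(h^{<g}(A), \one)$. This map factors through $\CH_0(A)_\bQ$, which gives the injectivity. Applying $\pi$ to the generic point of $\T$, as in \cite{BS}, we see that $\pi$ is represented by a cycle supported on $D \times \T$ for a divisor $D \subset \T$. So the cohomology of $R$ is supported on $D$. It contains the primal cohomology, because the left inverse factors through the Gysin map.
\end{proof}

\begin{remark}\label{higher}
Sections~\ref{secMotives} and~\ref{secUniversal} hold for every $g$. Suppose that, for some $g \ge 6$, smooth theta divisors in characteristic zero have property (S). Propositions~\ref{specialize} and~\ref{local} then give property (S), over every field, for the theta divisors on abelian $g$-folds whose geometric points have multiplicity at most $2$. In characteristic different from $3$, multiplicity $3$ may be allowed as well.
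\end{remark}

\section{Appendix}\label{secApp}

We prove Lemma~\ref{formal}. The arguments are those used for cohomological motives in \cite{AZ} and \cite{PL}.

\subsection{Parts (a) and (b)}
Part (a) follows from proper base change and the K\"unneth formula.

If $j : U \to X$ is an open immersion, then $j_!$ preserves $\cC$, and hence $\cN$. Indeed, a proper map $f : V \to U$ is the restriction over $U$ of a proper map $\bar f : \overline V \to X$, by Nagata's theorem. There is then a triangle
\[
	j_! f_* \one_V \to \bar f_* \one_{\overline V} \to \bar f_* \one_{\overline V \setminus V}.
\]

Let $q : \Spec k' \to \Spec k$ be a finite extension. The unit is a summand of $q_* \one$: use the trace in the separable case, and invariance under universal homeomorphisms in the purely inseparable case. So every $M \in \DM(k)$ is a summand of $q_* q^* M$, and $q^* M \in \cN(k')$ implies $M \in \cN(k)$.

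An object of $\cN$ over a field is built from finitely many generators by finitely many shifts, cones and passages to summands. By continuity, such a construction at a generic point of $X$ extends to an open neighborhood. This proves the second statement of (b). The first follows by noetherian induction, using the triangle $j_! j^* M \to M \to i_* i^* M$.

\subsection{Parts (c) and (d)}
We show by induction on $r = \dim X$ that
\begin{equation}\label{shriek}
	i^! \one_X \in \cC(Z) \quad \text{for every closed immersion } i : Z \to X.
\end{equation}
By localization, the induction hypothesis implies that $u_* \one \in \cC(Y)$ for every immersion $u$ into a scheme $Y$ of dimension less than $r$.

Suppose first that $X$ is regular and $Z$ is nowhere dense. Stratify $Z$ by connected regular subschemes $u_\alpha : Z_\alpha \to Z$, of codimension $c_\alpha \ge 1$ in $X$. By localization and absolute purity, $i^! \one_X$ is a successive extension of the motives
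\[
	u_{\alpha *} u_\alpha^! i^! \one_X \cong u_{\alpha *} \one \otimes \bL^{c_\alpha}.
\]
These lie in $\cN(Z)$. This proves (d) in dimension $r$, and hence \eqref{shriek} for regular $X$.

For general $X$, let $\mathcal E \subset \DM(X)$ be the thick subcategory of motives $M$ with $i^! M \in \cC(Z)$. By base change, it contains $f_* \one_V$ whenever $f : V \to X$ is proper and $V$ has dimension less than $r$, or is regular of dimension $r$. Let $q : X' \to X$ be the disjoint union of regular alterations of the irreducible components of $X$ \cite[Theorems~4.1 and~8.2]{dJ}. There is a dense open subset $j : U \to X$ over which $\one$ is a summand of $q_* \one$. Both $X \setminus U$ and its preimage in $X'$ have dimension less than $r$. By localization, $\mathcal E$ contains $j_! j^* q_* \one$, then its summand $j_! \one_U$, and then $\one_X$. This proves \eqref{shriek}.

By base change again, $i^!$ sends the generators of $\cC(X)$ to $\cC(Z)$. So it preserves $\cC$ and $\cN$. If $j$ is the complementary open immersion, the triangle
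\[
	i_* i^! j_! M \to j_! M \to j_* M
\]
shows that $j_*$ preserves them too. This proves (c). \qed

\end{document}
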